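\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amssymb,mathrsfs,times}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{pfclaim}{\noindent{\em Proof of the claim. }}{\hfill$\Diamond$\smallskip}
\renewcommand{\labelenumi}{(\roman{enumi})}
\def\A{\mathbb A}\def\D{\mathbb D}\def\F{\mathbb F}\def\G{\mathbb G}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cL{\mathscr L}\def\cK{\mathscr K}\def\cC{\mathscr C}\def\cF{\mathscr F}
\def\End{\operatorname{End}}\def\Hom{\operatorname{Hom}}
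\def\cEnd{\mathscr E\!nd\,}\def\cHom{\mathscr H\!om}
\def\ad{\operatorname{ad}}\def\rk{\operatorname{rk}}
\def\dlog{\operatorname{dlog}}\def\fm{\mathfrak m}

\begin{document}
\title{The structure of local monodromy on $p$-adic annuli and punctured discs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction (Notes from a Later Ascent)}

\subsection{How far the path had been cut}
Let $K$ be an algebraically closed field of characteristic zero, complete for a real valuation $v$ with $v(p)=1$. In \cite{Ra2}, Ramero studies \'etale local systems on the punctured disc over $K$, with coefficients in an ind-finite artinian local ring of residue characteristic $\ell\neq p$. For each value $\rho$ of $v(t)$, Huber's ramification theory assigns to such a sheaf $F$ of rank $d$ a sequence of \emph{breaks} $b_1(\rho)\le\dots\le b_d(\rho)$. Their sum $\delta_F$ is a convex function, and $F$ has \emph{bounded ramification} if the slopes of $\delta_F$ stay bounded as $\rho\to+\infty$.

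The main theorem of \cite{Ra2} (Th.4.2.42) splits a sheaf with bounded ramification according to its breaks, over an open set $U$ obtained by deleting infinitely many discs from a punctured disc. In the sequel \cite{Ra3}, local Fourier transforms are used to show that $U$ can be taken to be a punctured disc, of possibly smaller radius. This is the strongest earlier result that we know. It does not say what the summands are. The introduction of \cite{Ra3} leaves their classification open, even for break zero, and notes the lack of a functorial extension of germs to global sheaves.

\subsection{The view from the top}
We give the classification. The coefficient ring $\Lambda$ may be any complete noetherian local ring which contains $\mu_{p^\infty}$ and whose residue field is algebraic over $\F_\ell$. This covers the rings of \cite{Ra2}, and also $\ell$-adic coefficients. Let $[n]$ be the covering $t\mapsto t^n$. A \emph{Kummer sheaf} is one given by a representation of the Galois group $\hat\Z(1)$ of the tower of these coverings; it is \emph{tame} if only the $n$ prime to $p$ are involved. For an analytic function $f$, let $\cL(f)$ be the rank one sheaf attached to the equation $\log y=f$.

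\begin{thmA}
A local system with bounded ramification on a punctured disc is isomorphic, on a smaller punctured disc, to a finite sum
$$\bigoplus_j\,[n_j]_*(\cL(f_j)\otimes R_j)$$
with $f_j\in t^{-1}K[t^{-1}]$ and $R_j$ a Kummer sheaf.
\end{thmA}

This is the exact analogue of the Turrittin--Levelt theorem. It says that bounded ramification is the same as the meromorphic ramification of \cite{Ra1}, and that the sheaves of break zero are the Kummer sheaves. Theorem \ref{th_class} adds a description of the whole tensor category of germs, and a canonical extension to $\G_m$.

\subsection{How much ground must be given up}
Theorem A comes from an effective statement about arbitrary annuli. For an open interval $I$, let $\A(I)$ be the annulus $v(t)\in I$, and set $I[c]:=\{\rho\mid[\rho-c,\rho+c]\subset I\}$. Put
$$c(d):=d\Big(\lfloor\log_pd\rfloor+\frac3{p-1}\Big)\quad\text{if }d\ge p,\qquad c(d):=0\quad\text{if }d<p.$$

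\begin{thmB}
Let $F$ be a local system of rank $d$ on $\A(I)$ such that $\delta_{\cEnd F}$ is affine. On $\A(I[c(d)])$ we have $F\simeq\bigoplus_j[n_j]_*(N_j\otimes R_j)$, with $N_j$ of rank one and $R_j$ tame.
\end{thmB}

This resembles the Riemann existence theorem of Gabber and L\"utkebohmert (\cite{Lut}, \cite[Th.2.4.3]{Ra2}), but the margin depends on the rank and not on the order of the monodromy group. Its leading term is optimal: for $p\ge5$ and $d=p^k$ we have $c(d)=d(k+3/(p-1))$, and no margin smaller than $dk$ will do (proposition \ref{prop_sharp}). The break decomposition itself needs no margin at all:

\begin{thmC}
Let $E$ be a local system on $\A(I)$ with break functions $b_1\le\dots\le b_n$. Suppose that $b_m<b_{m+1}$ on $I$, and that $b_{m+1}+\dots+b_n$ is affine. Then $E=E'\oplus E''$ on $\A(I)$, where $E'$ has break functions $b_1,\dots,b_m$ and $E''$ has the others.
\end{thmC}

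In the proof of \cite[Th.4.2.42]{Ra2}, a radius $r_0$ is chosen below which the break functions are affine and do not cross. By theorem C, one may take for $U$ the whole open punctured disc of that radius.

\subsection{The route, and the borrowed equipment}
The starting point is lemma \ref{lem_rigid}: if $\delta_E$ is affine, every section of $E$ at a single point of the skeleton extends to the whole annulus. Applied to $\cEnd F$, it reduces theorem B to sheaves on which wild inertia acts irreducibly. For these, the first nonzero break of $\cEnd F$ is a concave function which climbs at a controlled rate to $p/(p-1)$. Once it has got there, theorem C shows that $F$ is induced from an annulus of degree $p$, and we begin again upstairs.

The ramification theory is that of \cite{Hu2} and \cite{Ra2}; we do not use \cite{Ra3}. The count in lemma \ref{lem_rigid} is modelled on Scott's inequality \cite{Sco}, and the twisting in lemma \ref{lem_convex} comes from \cite[Claim 4.2.22]{Ra2}. Several other ideas have their source in differential equations. The hypothesis on $\cEnd F$ is suggested by Kedlaya's numerical criterion \cite{Ked}, and theorem C is an \'etale counterpart of the decomposition theorems in \cite{KX}. Inducting on self-twists is in the spirit of Andr\'e \cite{And}, and the model for the canonical extension is Katz \cite{Kat}.

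\subsection{What is still unmapped}
We do not determine the lower order term of the best margin in theorem B. For $p=2,3$ our lower bound is only $dk/2$.

\section{Preliminaries on ramification}

\subsection{Annuli and local systems}\label{sec_not}
Set $\omega:=1/(p-1)$, so that $p\omega=1+\omega$. The letter $I$ denotes an open interval, possibly unbounded. We work with adic spaces \cite{Hu1}, and also use the Berkovich space of an annulus, which is a tree. A unit on an annulus has the form $at^e(1+h)$ with $a\in K^\times$ and $v(h)>0$ everywhere. Any unit $t(1+h)$ is again a coordinate.

Let $\fm$ be the maximal ideal of $\Lambda$ and $\bar\Lambda$ the residue field, and fix an imbedding $\mu_{p^\infty}(K)\subset\Lambda^\times$. A \emph{local system} $E$ is a compatible family of locally constant sheaves of free $\Lambda/\fm^j$-modules of finite rank. We put $\bar E:=E/\fm E$. On an affinoid, each member of the family descends to a finite subring and is trivialized by a finite \'etale covering \cite[4.1.2, 4.1.3]{Ra2}.

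Connected coverings remain connected over a complete algebraically closed extension of $K$. Such an extension therefore does not change global sections, and it does not change breaks \cite[Lemma 3.3.8]{Ra2}. We say that $K$ is \emph{large} if it is spherically complete with $v(K^\times)=\R$; this can always be achieved by an extension.

The sheaf $\cL(f)$ is induced by the $\mu_{p^\infty}$-torsor $\{y\mid v(y-1)>0,\ \log y=f\}$. We have $\cL(f+g)=\cL(f)\otimes\cL(g)$, and $\cL(f)$ is trivial if $f$ is constant or $v(f)>\omega$. For $q$ a power of $p$, let $\cK_q$ be the rank one sheaf induced by the $\mu_q$-torsor $y^q=t$.

\subsection{Breaks}\label{sec_breaks}
A \emph{branch} $z$ of a smooth curve is a point of rank two, that is, a tangent direction at a point $x$ of type 2. Its valuation $v_z$ takes values in $\R\times\Z$, ordered lexicographically. We write $\gamma=(\gamma^\flat,\gamma^\natural)$, and identify $c\in\R$ with $(c,0)$. A \emph{parameter} is an element $w$ with $v_z(w)=(0,1)$. For $\rho\in I\cap v(K^\times)$ the skeleton of $\A(I)$ has two branches $\rho^\pm$, with $v_{\rho^\pm}(t)=(\rho,\pm1)$. We recall what we need from \cite{Hu2} and \cite{Ra2}, in additive notation.

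\smallskip
(a) The henselized completed residue field $\kappa(z)$ is defectless, and has the same residue field as $K$ \cite[Lemma 5.3]{Hu2}. Its Galois group $G_z$ has a normal pro-$p$ subgroup $P_z$, with procyclic quotient cut out by the roots of order prime to $p$ of a parameter. Take a finite Galois extension with group $H$ and parameter $w$, and extend $v_z$ to it, with values in $\R\times\Q$. Set
$$i(\sigma):=v_z(\sigma w/w-1),\qquad\phi(\gamma):=\sum_{\sigma\in H}\min(\gamma,i(\sigma)),\qquad H^{\phi(\gamma)}:=\{\sigma\mid i(\sigma)\ge\gamma\}.$$
The classical formalism holds (\cite[\S2]{Hu2}, \cite[Ch.IV]{Se}). The upper numbering passes to quotients, and so defines subgroups $G_z^\gamma$. If $G'=\ker(G_z\to H)$, then $G'^\gamma=G'\cap G_z^{\phi(\gamma)}$. For $\gamma>0$ the graded piece $H^\gamma/H^{\gamma+}$ is killed by $p$ and centralized by $P_z$, because $\sigma\mapsto\sigma w/w-1$ imbeds it in the residue field.

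\smallskip
(b) The stalk of a local system splits as $E_z=\bigoplus_\gamma E_z(\gamma)$. Here $E_z(0)=E_z^{P_z}$, and for $\gamma>0$ the summand $E_z(\gamma)$ is fixed by $G_z^{\gamma+}$ and has no invariants under $G_z^\gamma$. The $\gamma$ that occur are the \emph{breaks}, counted with the ranks of the summands. They depend only on $\bar E$, and are the same for the dual. The tensor product of summands of breaks $\gamma,\gamma'$ has breaks at most $\max(\gamma,\gamma')$, with equality if $\gamma\ne\gamma'$ \cite[4.1.10]{Ra2}.

\smallskip
(c) If we group the summands according to $\gamma^\flat$, we obtain a decomposition which does not depend on the branch $z$ at $x$, and which extends to a neighbourhood of $x$ in the tree. We call the $\gamma^\flat$ the \emph{breaks at $x$}. At a small distance $s$ from $x$ along $z$, the summand $E_z(\gamma)$ continues to one of break $\gamma^\flat+s\gamma^\natural$. See \cite[3.3.29, 3.3.39, 4.1.18, 4.2.14]{Ra2} and the proof of \cite[Th.4.2.42]{Ra2}.

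These references treat the branches $\rho^\pm$. The independence of $z$ is a statement about valued fields, and its proof is the same for any branch. The linear variation follows in general from semistable reduction: above a short annulus along $z$, a Galois covering is a union of annuli, on one of which $w$ is a coordinate, and there $v(\sigma w/w-1)$ is an affine function with initial value and slope given by $i(\sigma)$.

\smallskip
(d) A local system of rank $n$ on $\A(I)$ thus has continuous piecewise linear \emph{break functions} $0\le b_1\le\dots\le b_n$ on $I$. Their sum $\delta_E$ is convex with integer slopes \cite[3.3.26, 4.1.8]{Ra2}. In particular, if $\delta_E$ is affine, so is $\delta_{E'}$ for every direct summand $E'$. For $m$ prime to $p$, the break functions of $[m]^*E$ are the $b_i(m\rho)$, since $\phi$ is then the identity.

\smallskip
(e) Let $X$ be a closed disc or a closed annulus. Its closure $X^c$ is obtained by adding one, respectively two, outward branches. For $E$ defined near $X^c$, with coefficients in a finite field, $H^i_c(X,E)$ is finite and vanishes unless $i=1,2$. Moreover \cite[Th.10.2]{Hu2}
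$$\chi_c(X,E)=\chi_c(X)\cdot\rk E-\sum_{z\in X^c\setminus X}\ \sum_\gamma\gamma^\natural\cdot\rk E_z(\gamma),$$
where $\chi_c(X)$ is $1$ for a disc and $0$ for an annulus. For $X=\A([\alpha,\beta])$ this reads $\chi_c(X,E)=\delta_E'(\alpha^-)-\delta_E'(\beta^+)$. So $\delta_E$ is affine exactly when $\chi_c(X,\bar E)=0$ for all closed subannuli $X$. It follows that, for a finite \'etale map $\pi$ between annuli, $\delta_{\pi_*E}$ is affine if and only if $\delta_E$ is.

Finally, for a locally constant sheaf $E$ of finite abelian $\ell$-groups, $H^2_c(X,E)$ is dual to $H^0(X,E^*)$, where $E^*$ is the Pontryagin dual \cite[\S7.5]{Hu1}.

\smallskip
(f) The break function of $\cL(t)$ is $\max(0,\omega-\rho)$ (\cite[Lemma 9.4]{Hu2}, \cite[Lemma 4.2.6]{Ra2}). By (d), that of $\cL(\lambda t^q)$ is $\max(0,\omega-v(\lambda)-q\rho)$ for every integer $q$ prime to $p$.

\subsection{Two computations in rank one}

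\begin{lemma}\label{lem_orderp}
Let $\theta$ be a character of $G_z$ of order $p$, cutting out the extension $\kappa(z)(u^{1/p})$. If $v_z(u)^\natural$ is prime to $p$, the break of $\theta$ is $p\omega$. Otherwise it is some $\gamma<p\omega$, and $\gamma^\natural$ is a nonzero integer.
\end{lemma}
\begin{proof}
Let $\sigma$ generate the Galois group and let $w$ be a parameter of the extension. The break is $p\cdot i(\sigma)$. The values of $1,w,\dots,w^{p-1}$ are distinct modulo the value group of $\kappa(z)$, so we may write $y:=u^{1/p}=\sum_{j<p}a_jw^j$, the nonzero terms having distinct values. For $0<j<p$ we have $v_z(\sigma w^j-w^j)=v_z(w^j)+i(\sigma)$. Since $\sigma y-y=(\zeta-1)y$ with $\zeta$ of order $p$, we get
$$\omega+v_z(y)=i(\sigma)+\min_{j\ge1}v_z(a_jw^j).$$
If $v_z(u)^\natural$ is prime to $p$, the minimum is $v_z(y)$. Otherwise $v_z(y)=v_z(a_0)$, and the minimum is $v_z(y)+\epsilon$, where $\epsilon>0$ and $p\epsilon^\natural$ is an integer prime to $p$.
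\end{proof}

In the first case of the lemma, $\phi(\gamma)=\min(p\gamma,\gamma+1)$. In any finite Galois extension we have $i(\sigma)\le\omega$ for $\sigma\neq1$, as one sees by passing to a power of $\sigma$ of prime order.

\begin{lemma}\label{lem_exp}
Let $g$ be analytic on $\A(I)$, and $z=\rho^\pm$. If $v_z(tg')<0$, the break of $\cL(g)$ at $z$ is $\omega-v_z(tg')$. Otherwise it is at most $\omega$.
\end{lemma}
\begin{proof}
For $g=at^n$ with $n$ prime to $p$, this is (f). Pullback along $[p]$ turns a break $\gamma>p\omega$ into $\gamma-1$, and a break $\gamma\le p\omega$ into one that is at most $\omega$. By induction on $v(n)$, the lemma holds for all monomials. Near $\rho$, the sheaf $\cL(g)$ is the product of the $\cL(a_nt^n)$ for finitely many terms of $g$. The values $v_z(na_nt^n)$ are pairwise distinct, so (b) applies.
\end{proof}

\section{Study of the break functions}

\subsection{Extension of sections}

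\begin{lemma}\label{lem_rigid}
Let $E$ be a local system on $\A(I)$ with $\delta_E$ affine. For every branch $z=\rho^\pm$, the map $H^0(\A(I),E)\to E_z^{G_z}$ is bijective.
\end{lemma}
\begin{proof}
By passing to the limit we may assume that $\Lambda$ is artinian. Let $X=\A([\alpha,\beta])\subset\A(I)$, and let $M_1,M_2$ be the Galois invariants of $E$ at the outward branches $\alpha^-,\beta^+$. We first show that $H^0(X,E)=M_j$ for $j=1,2$. For this we may suppose that $\Lambda$ is finite.

Filtering $E$ by the powers of $\fm$ and using (e), we find
$$\#H^1_c(X,E)=\#H^2_c(X,E)=\#H^0(X,E^*).$$
Sections over $X$ extend to $X^c$, so the exact sequence of the pair $(X^c,X)$ begins
$$0\to H^0(X,E)\to M_1\oplus M_2\to H^1_c(X,E).$$
Hence $\#M_1\cdot\#M_2\le\#H^0(X,E)\cdot\#H^0(X,E^*)$.

On the other hand, $H^0(X,E)\subset M_j$ and $H^0(X,E^*)\subset(E_z^*)^{G_z}$ for either outward branch $z$. The group $(E_z^*)^{G_z}$ is dual to the cokernel of $\tau-1$ on $E_z^{P_z}$, where $\tau$ generates $G_z/P_z$. It therefore has the same order as the kernel, which is $E_z^{G_z}$. So all these inclusions are equalities.

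Two closed annuli with a common outward branch thus have the same sections. Moving one endpoint at a time, we see that $H^0(X,E)$ is independent of $X$, and equals $H^0(\A(I),E)$.
\end{proof}

\begin{corollary}\label{cor_tame}
If $\delta_E$ is affine, there is a tame subsheaf $E^{\mathrm t}\subset E$ whose stalk at every $z=\rho^\pm$ is $E_z^{P_z}$.
\end{corollary}
\begin{proof}
Again we may assume that $\Lambda$ is artinian. For $m$ prime to $p$, the lemma applies to $[m]^*E$. If $m$ is sufficiently divisible, it identifies the global sections of $[m]^*E$ with $E_z^{P_z}$. These span a constant subsheaf, which is stable under $\mu_m$ and descends. The result does not change when $m$ is replaced by a multiple, so it is independent of $z$.
\end{proof}

\subsection{Convexity}

\begin{lemma}\label{lem_convex}
For any $E$ of rank $n$ on $\A(I)$, the sums $b_{m+1}+\dots+b_n$ are convex. Hence, if $\delta_E$ is affine, the sums $b_1+\dots+b_m$ are concave.
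\end{lemma}
\begin{proof}
We may take $K$ large. Set $\Psi(\rho,c):=\sum_i\max(b_i(\rho),c)$. Consider an affine function $l$ whose slope is a quotient of two integers prime to $p$, and which agrees with no $b_i$ on an interval. After a tame pullback the slope is an integer, and (f) provides a rank one sheaf $M$ with break function $\max(0,l)$. By (b) and continuity, $\Psi(\rho,l(\rho))=\delta_{E\otimes M}(\rho)$, which is convex in $\rho$.

Such $l$ are dense among affine functions, so $\Psi$ is convex on $I\times\R$. Then $\min_c(\Psi(\rho,c)-mc)$ is convex in $\rho$, and it equals $b_{m+1}+\dots+b_n$.
\end{proof}

\subsection{Splitting along a gap}

\begin{proof}[Proof of theorem C]
We look for an idempotent section of $\cEnd E$, which is uniquely determined by its stalks on the skeleton. So we may assume that $\Lambda$ is artinian and $K$ is large. Every point of the tree is then either $K$-rational, or the maximal point $x(a,r)$ of a disc $\D(a,r):=\{v(t-a)\ge r\}$.

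At a point $x$ where the $m$-th and $(m+1)$-th breaks differ, let $e_x$ be the projector onto the first $m$ breaks. By (c), $e_x$ extends to a neighbourhood of $x$. On any segment along which the gap persists, the $e_x$ are locally the germs of one section.

Take a $K$-point $a$ of the annulus, and rescale $t$ so that $v(a)=0$. Put $c_1:=b_m(0)$ and $c_2:=b_{m+1}(0)$. For $r\ge0$, let $h_1(r)\le\dots\le h_n(r)$ be the breaks at $x(a,r)$, each increased by $r$. These functions are continuous and piecewise linear, and $h_i(0)=b_i(0)$.

\begin{claim}\label{cl_gap}
For $0\le r<c_2$ we have $h_m(r)\le\max(c_1,r)$ and $h_{m+1}(r)\ge c_2$. Moreover, $h_{m+1}+\dots+h_n$ is constant on this range.
\end{claim}
\begin{pfclaim}
We may replace $E$ by $\bar E$. Choose $c\in(c_1,c_2)$ which is not the value of any $h_i$ on a subinterval of $[0,c_2]$. Let $M:=\cL(\lambda t)$ with $v(\lambda)=\omega-c$. Its break is $\max(0,c-\rho)$ on the skeleton, and $\max(0,c-r)$ at $x(a,r)$.

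Near $\rho=0$ we have $\delta_{E\otimes M}=m(c-\rho)+\sum_{i>m}b_i$, which is affine. Hence $\chi_c(X,E\otimes M)=0$ for the circle $X:=\A([0,0])$. All breaks of $E\otimes M$ at $x(a,0)$ are positive, so $H^2_c(X,E\otimes M)=0$, and therefore $H^1_c(X,E\otimes M)=0$.

Let $0<r<c$ and $D:=\D(a,r)$. The complement $X\setminus D$ is connected and contains $x(a,0)$, so $E\otimes M$ has no nonzero section on it. Thus $H^1_c(D,E\otimes M)$ injects into $H^1_c(X,E\otimes M)$, and vanishes. For all but finitely many $r$, the breaks of $E\otimes M$ at $x(a,r)$ are the positive numbers $\max(h_i(r),c)-r$. Then $H^2_c(D,E\otimes M)$ vanishes too. By (e), the sum of these breaks has slope $-n$ in $r$. Consequently
$$\sum_i\max(h_i(r),c)=mc+\sum_{i>m}b_i(0)\qquad\text{for }0\le r\le c.$$
By continuity this holds for every $c\in(c_1,c_2)$. For fixed $r$, the left side therefore has slope $m$ as a function of $c\in(\max(c_1,r),c_2)$. The claim follows.
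\end{pfclaim}

\begin{claim}\label{cl_disc}
For $r\in(c_1,c_2)$, the projector $e_{x(a,r)}$ extends to $D:=\D(a,r)$.
\end{claim}
\begin{pfclaim}
We may suppose that $\Lambda$ is finite. By claim \ref{cl_gap}, for $r$ in this range the first $m$ breaks at $x(a,r)$ vanish, and the others are positive, with sum of slope $m-n$. So, at the outward branch $z$ of $D$, the module $E_z^{P_z}$ is free of rank $m$. Also, by (e), $\chi_c(D,-)$ takes the value $m$ on $\bar E$ and on its dual. By d\'evissage,
$$\#H^0(D,E)=\#H^2_c(D,E^*)\ge(\#\Lambda)^m.$$
Hence $H^0(D,E)=E_z^{P_z}$. The same holds for $E^\vee:=\cHom(E,\Lambda)$. These two modules of sections are perfectly paired, and a pair of dual bases $(s_j),(s_j^\vee)$ gives the extension $\sum s_j\otimes s_j^\vee$.
\end{pfclaim}

Now fix a point $x_1$ of the skeleton. Let $U$ be the union of the connected open neighbourhoods of $x_1$ to which $e_{x_1}$ extends. In a tree, the intersection of two connected open sets is connected, so these extensions glue to a section $e$ over $U$. Suppose that $U$ is not the whole tree, and let $y$ be the first point outside $U$ on some path issuing from $x_1$.

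If the gap persists along the path up to and including $y$, then $e$ agrees with the $e_x$ before $y$. So $e$ glues with the extension of $e_y$ to a neighbourhood of $y$. Otherwise, by claim \ref{cl_gap}, the path has left the skeleton, and $y$ is interior to a disc $\D(a,r)$ as in claim \ref{cl_disc}, with the gap persisting up to $x(a,r)$. Then $e$ extends over this disc. In both cases $y\in U$, a contradiction.

So $e$ is a global section, and we take for $E'$ and $E''$ its image and kernel.
\end{proof}

\section{Study of the endomorphisms}

\subsection{Removing the tame part}

\begin{definition}
A local system $W$ on $\A(I)$ is \emph{primary} if $\delta_{\cEnd W}$ is affine and $(\cEnd W)^{\mathrm t}=\Lambda$.
\end{definition}

If $W$ is primary, each $P_{\rho^\pm}$ acts absolutely irreducibly on the stalk of $\bar W$. So the rank of $W$ is a power of $p$, and $\cEnd W=\Lambda\oplus\ad W$, where $\ad W$ is the part of trace zero.

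\begin{proposition}\label{prop_primary}
If $\delta_{\cEnd F}$ is affine, then $F\simeq\bigoplus_j[m_j]_*(W_j\otimes R_j)$ on $\A(I)$, with $m_j$ prime to $p$, $W_j$ primary and $R_j$ tame.
\end{proposition}
\begin{proof}
The sheaf $(\cEnd F)^{\mathrm t}$ is a tame sheaf of algebras, with stalk $\End_{\Lambda[P_z]}(F_z)$. This stalk is a product of matrix algebras over $\Lambda$, because $P_z$ acts through a finite $p$-group and $\Lambda$ contains $1/p$ and $\mu_{p^\infty}$. The tame group permutes the primitive central idempotents. An orbit of length $m$ cuts out a summand $[m]_*F_0$ of $F$. Here $\cEnd F_0$ is a summand of $[m]^*\cEnd F$, so $\delta_{\cEnd F_0}$ is affine, and $T:=(\cEnd F_0)^{\mathrm t}$ has stalk $M_n(\Lambda)$ for some $n$.

A generator of the tame group acts on $M_n(\Lambda)$ as conjugation by some $g\in\mathrm{GL}_n(\Lambda)$. This $g$ generates a profinite group, whose $p$-part consists of scalars. Replacing $g$ by its prime-to-$p$ part, we get a tame sheaf $R$ with $\cEnd R\simeq T$. Then $F_0=W\otimes R$ for $W:=\cHom_T(R,F_0)$. We have $\delta_{\cEnd F_0}=n^2\delta_{\cEnd W}$ and $\End_{\Lambda[P_z]}(W_z)=\Lambda$, so $W$ is primary.
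\end{proof}

\subsection{The first break}
In this section $\Lambda=\bar\F_\ell$ and $K$ is large.

\begin{lemma}\label{lem_first}
Let $V$ be a representation of $G_z$ of dimension $d>1$ which is irreducible under $P_z$. Let $\gamma$ be the smallest break of $\ad V$, and set $B:=\Lambda\oplus(\ad V)(\gamma)$. Then $B$ is a subalgebra of $\End V$, and one of the following holds.
\begin{enumerate}
\item $\gamma<p\omega$ and $|\gamma^\natural|\ge1/(d+1)$.
\item $\gamma=p\omega$ and $B\simeq\bigoplus_{j=0}^{p-1}\theta^j$, for a character $\theta$ of $G_z$ of order $p$. The line $\theta$ generates the algebra $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be the image of $G_z$ in $\mathrm{GL}(V)$. We have $\gamma>0$, and $B$ is the commutant of $H^{\gamma+}$. The commutant of $H^\gamma$ is $\Lambda$, so $V$ is irreducible under $H^\gamma$.

Decompose $B=\bigoplus B_\chi$ under the characters $\chi$ of $H^\gamma/H^{\gamma+}$. A nonzero element of $B_\chi$ intertwines $V$ with its twist by $\chi$. It is therefore invertible, and spans $B_\chi$. Hence $\Xi:=\{\chi\mid B_\chi\ne0\}$ is a nonzero $\F_p$-vector space. By (a), $P_z$ preserves each line $B_\chi$, so $G_z/P_z$ acts on $\Xi$.

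Suppose that $\chi\ne1$ has an orbit of length $m$. Then $B_\chi$ is a character of the Galois group of the tame extension of degree $m$. It has order $p$, since $u^p$ is a scalar for $u\in B_\chi$. In the normalization proper to that extension, its break is $(\gamma^\flat,m\gamma^\natural)$. By lemma \ref{lem_orderp}, either $\gamma=p\omega$, or $\gamma<p\omega$ and $|\gamma^\natural|\ge1/m$.

Assume that $\gamma=p\omega$. Pass to a tame extension whose Galois group fixes $\Xi$, and let $u_\chi$ be the Kummer class of $B_\chi$ there. By lemma \ref{lem_orderp}, the homomorphism $\chi\mapsto v(u_\chi)^\natural\bmod p$ is injective. It is also invariant under $G_z$. So $\Xi$ has order $p$ and trivial $G_z$-action, which gives (ii).

To obtain (i) it suffices to find a nontrivial orbit of length at most $d+1$. The commutator of elements of $B_\chi$ and $B_{\chi'}$ is a scalar, and defines an invariant alternating form $\Xi\times\Xi\to\mu_p$. Let $\Xi_0\subset\Xi$ be an irreducible submodule. We may identify it with a field $\F_{p^j}=\F_p(\zeta)$, on which a generator of $G_z/P_z$ acts by $\zeta$. Its nontrivial orbits have length $m$, the order of $\zeta$.

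If the form vanishes on $\Xi_0$, then $\bigoplus_{\chi\in\Xi_0}B_\chi$ is a commutative semisimple subalgebra of $\End V$, and so $m<p^j\le d$. Otherwise $\Xi_0$ is self-dual, so $\zeta^{-1}=\zeta^{p^i}$ for some $0\le i<j$. Then $j$ divides $2i$, so $i=0$ or $i=j/2$. As $m$ divides $p^i+1$ and $p^j\le d^2$, we get $m\le d+1$.
\end{proof}

\begin{proposition}\label{prop_step}
Let $W$ be primary of rank $d>1$ on $\A(I)$. Let $b\in[0,p\omega]$ be a lower bound for the break functions of $\ad W$, and suppose that
$$J:=I[(d+1)(p\omega-b)]$$
is not empty. Then there is a coordinate $u=t(1+h)$ on $\A(J)$ with the following property. If $\pi:\A(J/p)\to\A(J)$ is the covering $w^p=u$, then $W\simeq\pi_*W_1$ on $\A(J)$, where $W_1$ is primary and all break functions of $\ad W_1$ are at least $\omega$.
\end{proposition}
\begin{proof}
Let $b_1\le b_2\le\cdots$ be the break functions of $\ad W$. By lemma \ref{lem_convex}, each sum $b_1+\dots+b_j$ is concave. The smallest break at $\rho^+$ is $(b_1(\rho),b_1'(\rho^+))$, so $b_1\le p\omega$ by lemma \ref{lem_first}.

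Suppose that $b_1(\rho)<p\omega$ for some $\rho\in J$. Then $|b_1'(\rho^+)|\ge1/(d+1)$. By concavity, $b_1<b$ at one of the two points $\rho\pm(d+1)(p\omega-b)$ of $I$, which is absurd. So $b_1=p\omega$ on $J$, and case (ii) of lemma \ref{lem_first} holds at every $\rho^+$ with $\rho\in J$.

It follows that $b_1=\dots=b_{p-1}=p\omega$ on $J$, and that $b_p$ is not identically $p\omega$. Since $b_p$ is then concave on $J$ and at least $p\omega$, we have $b_p>p\omega$ throughout $J$. Theorem C now gives a subsheaf $\mathscr B\subset\cEnd W$ of rank $p$ on $\A(J)$, whose stalk at each $\rho^+$ is the algebra $B$ of lemma \ref{lem_first}(ii).

The break functions of $\cEnd\mathscr B$ are constant. By lemma \ref{lem_rigid}, the projector onto the line $\theta$ at one branch extends to $\A(J)$, and cuts out a rank one subsheaf $N\subset\mathscr B$. Multiplication gives $N^{\otimes p}\simeq\Lambda$. Hence $\mathscr B\simeq\pi_*\Lambda$ as a sheaf of algebras, for a $\mu_p$-torsor $\pi$.

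As $K$ is large, line bundles on $\A(J)$ are trivial \cite{Laz}. So $\pi$ is obtained by extracting the $p$-th root of a unit $u=at^e(1+h)$. By lemma \ref{lem_orderp}, $e$ is prime to $p$. Replacing $u$ by a power and removing $p$-th powers, we may take $a=e=1$.

Being a $\mathscr B$-module, $W$ is of the form $\pi_*W_1$. The sheaf
$$\pi_*\cEnd W_1=\mathscr B\oplus\pi_*\ad W_1$$
is a direct summand of $\cEnd W$. So $\delta_{\cEnd W_1}$ is affine, by (d) and (e). Moreover, all breaks of $\pi_*\ad W_1$ exceed $p\omega$. For the covering $\pi$ we have $\phi(\omega)=p\omega$, so $G_z^{p\omega+}$ is the ramification subgroup of index $\omega+$ upstairs. Thus all breaks of $\ad W_1$ exceed $\omega$. In particular, $W_1$ is primary.
\end{proof}

\subsection{The normal form on an annulus}
We return to general $K$ and $\Lambda$.

\begin{proposition}\label{prop_induced}
Let $W$ be primary of rank $d=p^k>1$ on $\A(I)$. Then $W\simeq[d]_*N$ on $\A(I[d(k+3\omega)])$, with $N$ of rank one.
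\end{proposition}
\begin{proof}
We may assume that $I[d(k+3\omega)]\neq\varnothing$. Suppose first that $\Lambda=\bar\F_\ell$ and $K$ is large. Apply proposition \ref{prop_step} $k$ times, first with $b=0$ and then with $b=\omega$. After $j$ steps the rank is $d/p^j$, and lengths upstairs are multiplied by $p^j$ when measured in $v(t)$. The total margin is therefore
$$(d+1)p\omega+\sum_{j=1}^{k-1}(d+p^j)=d(k+2\omega).$$
So, with $J:=I[d(k+2\omega)]$, we have $W\simeq\pi_*N$, where $\pi:\A(J/d)\to\A(J)$ is a composite of $k$ coverings $w_{j+1}^p=w_j(1+h_j)$. Here $w_0=t$; put $w:=w_k$.

Taking logarithmic derivatives, we find $\dlog t=d\cdot(1+\epsilon)\dlog w$ with $v(\epsilon)>0$ on $\A(J/d)$. The residue of $\dlog t$ is $d$, so $\epsilon=\sum_{n\ne0}\epsilon_nw^n$. On $\A((J/d)[\omega])$ we have
$$v(\epsilon_nw^n/n)>|n|\omega-v(n)\ge\omega.$$
Hence $\tilde w:=w\exp(\sum_n\epsilon_nw^n/n)$ is a coordinate on that annulus, and $t/\tilde w^d$ is constant. So $\pi$ is isomorphic to $[d]$ over $\A(J[d\omega])$, as required.

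Now let $K$ and $\Lambda$ be arbitrary, and restrict everything to $\A(J[d\omega])$. Put $M:=\cHom(W,W\otimes\cK_d)$. By the first case, $\bar W\simeq\bar W\otimes\bar\cK_d$ after extending $K$ and $\bar\Lambda$. So $\delta_M$ is affine, and $M^{\mathrm t}$ has rank one. The evaluation map $M^{\mathrm t}\otimes W\to W\otimes\cK_d$ is an isomorphism, since it is nonzero modulo $\fm$ and $\bar W$ is irreducible. Taking determinants shows that $(M^{\mathrm t})^{\otimes d}$ is trivial. As $M^{\mathrm t}$ is tame and $d$ is a power of $p$, the sheaf $M^{\mathrm t}$ is trivial.

We thus have an isomorphism $W\to W\otimes\cK_d$, whose $d$-th iterate is a scalar in $\Lambda^\times$. The group $\Lambda^\times$ is $p$-divisible, because $\bar\Lambda^\times$ is a torsion group containing $\mu_{p^\infty}$. So we may arrange that the scalar is $1$. Then $W$ is a module over $\bigoplus_{j=0}^{d-1}\cK_d^{\otimes-j}=[d]_*\Lambda$, which is the assertion.
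\end{proof}

\begin{proof}[Proof of theorem B]
By proposition \ref{prop_primary}, it suffices to treat a summand $[m]_*(W\otimes R)$, where $W$ is primary of rank $p^k$ and $mp^k\le d$. If $k=0$ there is nothing to prove. Otherwise, proposition \ref{prop_induced} gives $W\simeq[p^k]_*N$ after removing a margin of $p^k(k+3\omega)$ from $I/m$. This corresponds to a margin of $mp^k(k+3\omega)\le c(d)$ in $I$. The summand is then $[mp^k]_*(N\otimes[p^k]^*R)$.
\end{proof}

\begin{remark}
Theorem B also says something about an arbitrary $F$. On a closed annulus $X$, the function $\delta_{\cEnd F}$ has at most $-\chi_c(X,\cEnd\bar F)$ corners, by (d) and (e). The normal form holds on every subannulus at distance more than $c(d)$ from these corners and from the ends.
\end{remark}

\subsection{The size of the margin}

\begin{proposition}\label{prop_sharp}
Let $d=p^k>1$ and $\Lambda=\bar\F_\ell$. If theorem B holds in rank $d$ with a constant $c$ in place of $c(d)$, then $c\ge dk/2$. If $p\ge5$, then $c\ge dk$.
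\end{proposition}
\begin{proof}
On $v(y)<0$ consider the map $t=\pi(y):=y^d+y^{d-1}$. It is finite of degree $d$ onto the annulus $v(t)<0$, and
$$y\pi'(y)/\pi(y)=d-1/(y+1).$$
Its only critical point there is $y_0:=(1-d)/d$. This point is simple, and lies over a point $t_0$ with $v(t_0)=-dk$. The break functions of $\pi_*\Lambda$ add up to the valuation of the discriminant \cite[Lemma 3.3.10]{Ra2}, so
$$\delta_{\pi_*\Lambda}(\rho)=d\cdot v(y\pi'/\pi)=\min(-\rho,dk).$$

Fix a small $\epsilon>0$, a polynomial $g$ with $g'=y\pi'$, and $\lambda\in K$ of very negative valuation. If $p\ge5$, let $Q$ be the rank one sheaf given by $\sqrt{y-y_0}$; otherwise let $Q:=\Lambda$. Away from $t_0$, put
$$F_0:=\pi_*(\cL(\lambda g)\otimes Q).$$
Then $\cEnd F_0=\pi_*\Lambda\oplus E$. If $y_1,\dots,y_d$ are the roots of $\pi(y)=t$, then $E$ becomes, on the Galois closure of $\pi$, a sum of tame twists of the sheaves $\cL(\lambda(g(y_i)-g(y_j)))$ with $i\ne j$.

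\begin{claim}\label{cl_example}
On $(-2dk,-\epsilon)$, the breaks of $E$ are the numbers $\omega-v(\lambda t(y_i-y_j))$.
\end{claim}
\begin{pfclaim}
By continuity we may discard finitely many $\rho$, and assume that the Galois closure is a union of annuli near $\rho$. Let $w$ be a coordinate on one of them. For $\gamma\ge\omega$, the formula for the different gives
$$\phi(\gamma)-\gamma=\sum_{\sigma\ne1}i(\sigma)=v(\dlog t/\dlog w).$$
This quantity is bounded on our interval. So is $v(y_i-y_j)$, since the product of the $y_i-y_j$ is a discriminant. The function $f:=\lambda(g(y_i)-g(y_j))$ satisfies $df/dt=\lambda(y_i-y_j)$. By lemma \ref{lem_exp} and the choice of $\lambda$, the break of $\cL(f)$ upstairs is $\omega-v(w\,df/dw)>\omega$. Applying $\phi$ gives $\omega-v(t\,df/dt)$.
\end{pfclaim}

We have $\sum_{i\ne j}v(y_i-y_j)=d\cdot v(\pi'(y))=\delta_{\pi_*\Lambda}(\rho)+(d-1)\rho$. So, by the claim, $\delta_{\cEnd F_0}$ is affine on $(-2dk,-\epsilon)$: the corners of $\delta_{\pi_*\Lambda}$ and $\delta_E$ cancel.

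Next, $F_0$ is not in normal form near any $\rho\in(-dk,-\epsilon)$. Indeed, $P_{\rho^+}$ permutes the $y_i$ transitively and has no invariants in $E$, so it acts irreducibly on $F_0$. A normal form would thus be $[d]_*N$, and $\cEnd F_0$ would contain $[d]_*\Lambda$. The breaks of $[d]_*\Lambda$ are at most $k+\omega$, hence smaller than those of $E$. This forces $[d]_*\Lambda\simeq\pi_*\Lambda$ at $\rho^+$. But $\delta_{[d]_*\Lambda}=dk>-\rho$, a contradiction. Taking $I=(-dk,-\epsilon)$ and letting $\epsilon\to0$, we get $c\ge dk/2$.

Now let $p\ge5$. We shall modify $F_0$ on a small disc around $t_0$, so as to obtain a local system on all of $\A((-2dk,-\epsilon))$. This does not affect the skeleton, and so it yields $c\ge dk$.

Near $y_0$, choose a coordinate $\eta$ with $t-t_0=\eta^2$. Then
$$g=g_0(\eta^2)+a\eta^3+(\text{odd terms of higher order}),\qquad a\ne0.$$
Let $D$ be the closed disc around $t_0$ given by $v(\lambda a\eta^3)\ge\omega$. For $v(\lambda)$ negative enough, $D$ is as small as we like, and the higher odd terms of $\lambda g$ have valuation greater than $\omega$ near $D$. Near $D$, therefore, $F_0$ is the sum of $d-2$ rank one sheaves which are lisse at $t_0$, and of
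$$\cL(\lambda g_0)\otimes[2]_*(\cL(\lambda a\eta^3)\otimes Q),$$
where $[2]$ is the map $\eta\mapsto\eta^2$. After rescaling $\eta$, the sheaf $\cL(\lambda a\eta^3)$ is the lift of an Artin--Schreier sheaf $\cL_\psi(\eta^3)$ on the affine line over the residue field. (If $\varpi^{p-1}=-p$, the substitution $Y=1+\varpi Z$ reduces $Y^p=\exp(p\varpi x)$ to $Z-Z^p=x$.)

Over the residue field, the Fourier transform of a suitable $\cL_\psi(a'x^3)$ is lisse of rank two on the affine line. Its monodromy at infinity is $[2]_*(\cL_\psi(\eta^3)\otimes\cK)$, with $\cK$ the quadratic Kummer sheaf. This follows from stationary phase \cite{Lau} and from \cite[Th.0.3]{Fu} with $r=1$, $s=3$, which requires $p\ge5$.

Reduce this Airy sheaf modulo $\ell$; its monodromy at infinity stays irreducible. Its lift to $D$ extends to a slightly larger disc. At the outward branch of $D$ the lift is isomorphic to $[2]_*(\cL(\lambda a\eta^3)\otimes Q)$, so the two are isomorphic on a thin annulus around $D$. Gluing along this annulus gives the required modification.
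\end{proof}

\section{Germs at the puncture}

\subsection{Rank one}
A punctured disc is an annulus $\A((\alpha,+\infty))$.

\begin{proposition}\label{prop_rankone}
Let $N$ be a local system of rank one on a punctured disc. On a smaller punctured disc, $N\simeq\cL(f)\otimes R$, where $R$ is a Kummer sheaf and $f$ is an entire function of $t^{-1}$ without constant term. The ramification of $N$ is bounded if and only if $f$ is a polynomial in $t^{-1}$.
\end{proposition}
\begin{proof}
Each $(\Lambda/\fm^j)^\times$ is the product of $\mu_{p^\infty}$ and a torsion group of order prime to $p$. Accordingly, $N$ is a product of two factors. On a closed annulus, line bundles are trivial, and for $n$ prime to $p$ the units modulo $n$-th powers are generated by $t$. So the second factor is tame, and we may assume that $N$ comes from a $\mu_{p^\infty}$-torsor.

Fix $\alpha$ such that $N$ is defined on $X_\beta:=\A([\alpha,\beta])$ for all $\beta>\alpha$. On $X_\beta$, the sheaf $N$ is given by the $q$-th roots of a unit $t^e(1+h)$, for some power $q$ of $p$. That is, $N\simeq\cK_q^{\otimes e}\otimes\cL(g_\beta)$ with $g_\beta=q^{-1}\log(1+h)$. We may drop the constant term of $g_\beta$.

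\begin{claim}
If $\cK_q^{\otimes e}\otimes\cL(g)$ is trivial on a closed annulus, then $q$ divides $e$, and $v(tg')\ge0$ there.
\end{claim}
\begin{pfclaim}
Multiplying $q$ and $e$ by a power of $p$, we may assume that $v(qg)>\omega$. Then $t^e\exp(qg)=u^q$ for a unit $u$. So $q$ divides $e$, and $tg'=tu'/u-e/q$.
\end{pfclaim}

By the claim, $R:=\cK_q^{\otimes e}$ is independent of $\beta$. Write $tg_\beta'=\sum_{n\ne0}c_n(\beta)t^n$. For $\beta'>\beta$ and $n>0$, the claim also gives
$$v(c_{-n}(\beta)-c_{-n}(\beta'))\ge n\beta,\qquad v(c_n(\beta)-c_n(\beta'))\ge-n\alpha.$$
Hence $c_{-n}(\beta)$ has a limit $c_{-n}$ as $\beta\to+\infty$, and $v(c_{-n}-c_{-n}(\beta))\ge n\beta$. For each $\beta$ we thus have $v(c_{-n})\ge n\beta$ when $n$ is large. So $f:=-\sum_{n>0}c_{-n}t^{-n}/n$ is entire in $t^{-1}$. Also, there is $C\ge0$ with $v(c_n(\beta))\ge-n\alpha-C$ for all $n>0$ and all large $\beta$.

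Put $s:=C+2$. On $\A([\alpha+s,\beta-s])$, the term of degree $n$ of $g_\beta-f$ has valuation at least $|n|s-C-v(n)>\omega$. So $N\simeq\cL(f)\otimes R$ on this annulus for every large $\beta$, and therefore on $\A((\alpha+s,+\infty))$.

If $f\ne0$, lemma \ref{lem_exp} shows that the break of $N$ is $\omega-v(tf')$ for large $\rho$. The slopes of this function are bounded exactly when $f$ is a polynomial.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of theorem A]
Let $F$ have rank $d$ and bounded ramification. By (b), $\delta_{\cEnd F}\le d^2\delta_F$. So $\delta_{\cEnd F}$ grows at most linearly. It is convex with integer slopes, hence affine on some half-line $(\alpha,+\infty)$. By theorem B,
$$F\simeq\bigoplus_j[n_j]_*(N_j\otimes R_j)\qquad\text{on }\A((\alpha+c(d),+\infty)).$$
Each summand has bounded ramification. Euler characteristics are unchanged by $[n_j]_*$, so by (e) the same is true of $N_j$. Now apply proposition \ref{prop_rankone}.
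\end{proof}

Let $\Phi:=\bigcup_nt^{-1/n}K[t^{-1/n}]$, with its action of $\hat\Z(1)$. Let $\cC$ be the tensor category of finite free $\Lambda$-modules $V=\bigoplus_{f\in\Phi}V_f$, equipped with a continuous action of $\hat\Z(1)$ such that $\sigma V_f=V_{\sigma f}$.

Given $V$, choose $n$ such that every $f$ which occurs is a polynomial in $t^{-1/n}$. Each $V_f$ is a representation of $n\hat\Z(1)$, and so defines a Kummer sheaf $R_f$ in the variable $t^{1/n}$. The action of $\hat\Z(1)$ gives a descent datum on $\bigoplus_f\cL(f)\otimes R_f$ for the covering $[n]$. We obtain a local system $\cF(V)$ on $\G_m$, independent of $n$, which is a Kummer sheaf near $t=\infty$. Since $\cL(f+g)=\cL(f)\otimes\cL(g)$, the functor $\cF$ is a tensor functor.

\begin{theorem}\label{th_class}
Taking the germ of $\cF(V)$ at $t=0$ gives a tensor equivalence from $\cC$ to the category of germs of local systems with bounded ramification. In particular:
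\begin{enumerate}
\item such germs have a functorial extension to $\G_m$, compatible with tensor products and Kummer at infinity;
\item if $\Lambda$ is a field, their tannakian group is $T\rtimes\hat\Z(1)$, where $T$ is the diagonalizable group with character group $\Phi$.
\end{enumerate}
\end{theorem}
\begin{proof}
Kummer sheaves have constant break functions. For $f\ne0$, the break of $\cL(f)$ is eventually affine with positive slope, by lemma \ref{lem_exp}. In view of (e), it follows that $\cF(V)$ has bounded ramification. It also follows that, for $f\ne g$, there is no nonzero map from $\cL(f)\otimes R$ to $\cL(g)\otimes R'$ on any punctured disc, when $R$ and $R'$ are Kummer sheaves. For $f=g$, such maps are just the maps of representations, because the Kummer coverings of a punctured disc are connected. By descent, the functor is fully faithful.

Finally, $[n]_*(\cL(f)\otimes R)$ is the image of the object of $\cC$ induced from the representation $R$ of $n\hat\Z(1)$, placed in degree $f$. So the functor is essentially surjective, by theorem A.
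\end{proof}

The break decomposition can now be read off from the grading. Suppose that $f\in\Phi$ has leading term $at^{-q}$. For the covering $[n]$ and $\gamma\ge\omega$ we have $\phi(\gamma)=\gamma+v(n)$. So, by lemma \ref{lem_exp}, the part of $\cF(V)$ belonging to the orbit of $f$ has the single break function $q\rho+\omega-v(qa)$ for large $\rho$. In the notation of \cite[Th.4.2.42]{Ra2}, the summand $M(q,c)$ with $q>0$ therefore collects the $f$ of degree $q$ with $|qa|=|p|^\omega/c$. The summands with $q=0$ make up the Kummer sheaf $\cF(V_0)$.

\begin{thebibliography}{Ra2}
\bibitem[And]{And} Y. Andr\'e, Filtrations de type Hasse--Arf et monodromie $p$-adique, \emph{Invent. Math.} 148 (2002).
\bibitem[Fu]{Fu} L. Fu, Calculation of $\ell$-adic local Fourier transformations, \emph{Manuscripta Math.} 133 (2010); arXiv:math/0702436.
\bibitem[Hu1]{Hu1} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.
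\bibitem[Hu2]{Hu2} R. Huber, Swan representations associated with rigid analytic curves, \emph{J. reine angew. Math.} 537 (2001).
\bibitem[Kat]{Kat} N. Katz, On the calculation of some differential Galois groups, \emph{Invent. Math.} 87 (1987).
\bibitem[Ked]{Ked} K. Kedlaya, Good formal structures for flat meromorphic connections, I: Surfaces, \emph{Duke Math. J.} 154 (2010).
\bibitem[KX]{KX} K. Kedlaya, L. Xiao, Differential modules on $p$-adic polyannuli, \emph{J. Inst. Math. Jussieu} 9 (2010).
\bibitem[Lau]{Lau} G. Laumon, Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil, \emph{Publ. Math. IH\'ES} 65 (1987).
\bibitem[Laz]{Laz} M. Lazard, Les z\'eros des fonctions analytiques d'une variable sur un corps valu\'e complet, \emph{Publ. Math. IH\'ES} 14 (1962).
\bibitem[L\"ut]{Lut} W. L\"utkebohmert, Riemann's existence problem for a $p$-adic field, \emph{Invent. Math.} 111 (1993).
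\bibitem[Ra1]{Ra1} L. Ramero, On a class of \'etale analytic sheaves, \emph{J. Algebraic Geom.} 7 (1998).
\bibitem[Ra2]{Ra2} L. Ramero, Local monodromy in non-archimedean analytic geometry, \emph{Publ. Math. IH\'ES} 102 (2005), 167--280. Numbering as in arXiv:math/0310418, fifth release.
\bibitem[Ra3]{Ra3} L. Ramero, Hasse--Arf filtrations in $p$-adic analytic geometry, \emph{J. Algebraic Geom.} 21 (2012). Cited from arXiv:math/0703225, fourth release.
\bibitem[Sco]{Sco} L. Scott, Matrices and cohomology, \emph{Ann. of Math.} 105 (1977).
\bibitem[Se]{Se} J.-P. Serre, \emph{Local fields}, Springer, 1979.
\end{thebibliography}
\end{document}
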